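\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[bookmarks=false]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prob}[thm]{Problem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\QQ}{\mathbb Q}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Rational points on regular varieties]{Heights and rational points on regular varieties that are not geometrically normal}
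\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study a regular projective variety $X$ over a function field of positive characteristic by comparing it with the normalization $Y$ of its base change to the perfect closure.
We prove Vojta's height inequality for the separable points of $X$ when $-K_Y$ is pseudo-effective, and we show that the height attached to $K_X$ is bounded below when $K_X$ is nef.
As an application, we extend to all dimensions the finiteness theorem of Samuel and Voloch for curves that change genus.
For example, over a finitely generated field, a regular projective variety of Picard number one that is not geometrically normal has finitely many rational points.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{section:intro}

Our starting point is the following generalization of Mordell's conjecture, due to Lang and Vojta (see \cite{Voj87}).

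\begin{conj}\label{conj:LV}
Let $X$ be a smooth projective variety of positive dimension over a number field $K$, and let $A$ be an ample divisor on $X$.
\begin{itemize}
\item[(1)] If $K_X$ is big, then $X(K)$ is not Zariski dense.
\item[(2)] For each $\varepsilon>0$, the algebraic points $x$ of bounded degree outside a proper closed subset satisfy
$$h_{K_X}(x)\le d(x)+\varepsilon h_A(x)+O(1),$$
where $d(x)$ is the logarithmic discriminant.
\end{itemize}
\end{conj}

Over a function field of characteristic $p>0$, both statements fail without further hypotheses, even for non-isotrivial varieties (see \cite{Gas16}).
Among the positive results for smooth varieties are Kim's height inequalities for curves \cite{Kim97} and the theorem of Gillet and R\"ossler on varieties with ample cotangent bundle \cite{GR13}.

Since such a field is imperfect, it also carries regular varieties that are not smooth.
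In dimension one, these are the curves whose genus drops after an inseparable base change \cite{Tat52}.
By the work of Samuel \cite{Sam66} and Voloch \cite{Vol91}, such a curve over a global field has finitely many rational points, even when it is geometrically rational.
This leads to the following problem.

\begin{prob}\label{prob}
Extend the theorem of Samuel and Voloch to regular projective varieties of arbitrary dimension.
\end{prob}

Oesterl\'e \cite{Oes84} proved finiteness for wound unipotent groups of dimension less than $p-1$ over global fields, and his question on groups with infinitely many points was answered by Overkamp and Suzuki \cite{OvS23}.
Oguiso and Schr\"oer \cite{OS20} found regular, geometrically non-normal hypersurfaces that are geometrically rational but not unirational.
In the other direction, Voloch \cite{Vol95} constructed a surface of general type over $\mathbb F_p(t)$ that is fibered in curves changing genus and has a dense set of rational points.
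An answer to Problem~\ref{prob} must therefore take into account the positivity of the non-smooth locus.
We give an answer of this kind.

The notation below is used throughout.
Let $k$ be a perfect field of characteristic $p>0$, and let $K$ be a finitely generated extension of $k$ of positive transcendence degree.
Let $X$ be a regular, geometrically integral, projective variety over $K$ of dimension $n\ge1$.
Let $Y$ be the normalization of $X\otimes_KK^{1/p^\infty}$.
Let $\Sigma$ be the divisorial part of the non-smooth subscheme of $X$ (Definition~\ref{defn:Sigma}).
Thus $\Sigma=0$ if and only if $X$ is geometrically normal.

\begin{thm}[Theorem~\ref{thm:points}]\label{thm:points_intro}
Suppose that $k$ is finite.
\begin{itemize}
\item[(1)] The set $X(K)$ is not Zariski dense in each of the following cases:
\begin{itemize}
\item[(a)] $\kappa(X,\Sigma)\ge1$;
\item[(b)] one of $K_X$ and $-K_Y$ is big and the other is pseudo-effective;
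\item[(c)] $K_X$ is nef and $\kappa(Y,-K_Y)\ge1$.
\end{itemize}
\item[(2)] The set $X(K)$ is finite in each of the following cases:
\begin{itemize}
\item[(a)] some ample divisor is supported in $\Supp\Sigma$;
\item[(b)] one of $K_X$ and $-K_Y$ is ample and the other is nef.
\end{itemize}
\end{itemize}
\end{thm}

There is no restriction on $p$, $n$ or the transcendence degree of $K$, and no resolution of singularities is used.
Case~(2)(a) yields the next statement, which for $n=1$ recovers the theorem of Samuel and Voloch.

\begin{cor}[Corollary~\ref{cor:rho1}]
Suppose that $k$ is finite and that $X$ has Picard number one, for instance that $X$ is a complete intersection in projective space with $n\ge3$.
If $X$ is not geometrically normal, then $X(K)$ is finite.
\end{cor}

Theorem~\ref{thm:points_intro} is deduced from two estimates for heights.
The first gives the analog of Conjecture~\ref{conj:LV}~(2), with no bound on the degree of the points.

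\begin{thm}[Theorem~\ref{thm:Vojta}]\label{thm:Vojta_intro}
For all $x\in X(K^{\mathrm{sep}})$, we have
$$h_{K_X}(x)\le h_{K_Y}(x)+d(x)+O(1).$$
In particular, if $-K_Y$ is pseudo-effective, then Vojta's inequality holds for the separable points of $X$.
\end{thm}

The second estimate would follow from the abundance conjecture, which we do not assume.

\begin{thm}[Theorem~\ref{thm:lower}]\label{thm:lower_intro}
If $K_X$ is nef, then $h_{K_X}$ is bounded below on $X(\overline K)$.
\end{thm}

Both proofs take place on a model of $X$ over $k$.
This model is smooth over $k$ along its generic fiber, however singular $X_{\overline K}$ may be.
The proof of Theorem~\ref{thm:Vojta_intro} is elementary.
It quantifies the fact that a section of a regular scheme lies in the smooth locus \cite[\S3.1]{BLR90}, by the classical device of pulling back differentials along a point, as in \cite{Sam66,Voj91,Kim97}.
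The proof of Theorem~\ref{thm:lower_intro} uses Frobenius trace maps.
It adapts Ejiri's method \cite{Eji19} for generating direct images without hypotheses on the geometric generic fiber, which builds on work of Patakfalvi \cite{Pat14} and of Popa and Schnell \cite{PS14}.

The condition in Theorem~\ref{thm:points_intro}~(1)(a) cannot be weakened to $\Sigma\ne0$ (Example~\ref{eg:dense}).
We do not know whether the Iitaka dimension there can be replaced by the numerical dimension.
Our results give no information on the density of rational points when $X$ is smooth.

Section~\ref{section:notation} fixes conventions on heights.
Section~\ref{section:Jacobian} compares two Jacobian ideals and the conductor.
The upper and lower bounds for heights are established in Sections~\ref{section:upper} and~\ref{section:lower}, and are applied in Section~\ref{section:main}.
Section~\ref{section:examples} gives examples in every dimension and characteristic.

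\section{Notation and conventions}\label{section:notation}

A \textit{variety} is an integral separated scheme of finite type over a field.
We fix a normal projective variety $B$ over $k$ with function field $K$, and a very ample divisor $H$ on $B$.
Put $r:=\dim B\ge1$.

A \textit{model} of $X$ is a normal projective $k$-variety $\cX$ together with a morphism $f:\cX\to B$ whose generic fiber is $X$.
Finitely many given divisors on $X$ extend to Cartier divisors on a suitable model, since each is a difference of very ample divisors.

For $x\in X(\overline K)$, let $\nu:B_x\to B$ be the normalization of $B$ in $K(x)$.
The \textit{degree} of a Weil divisor $D$ on $B_x$ is $\deg D:=D\cdot(\nu^*H)^{r-1}$.
The point $x$ defines a map $\sigma_x:B_x\dashrightarrow\cX$, which is a morphism outside a subset of codimension at least two.
For a $\QQ$-Cartier divisor $\cE$ on $\cX$, we set
$$h_{\cE}(x):=\frac{\deg\sigma_x^*\cE}{[K(x):K]}.$$
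Up to a bounded function, this depends only on the $\QQ$-linear equivalence class of $E=\cE|_X$, and we also denote it by $h_E$.
We use the following standard properties (see \cite[Chapters~3 and~4]{Lan83}).
\begin{itemize}
\item[(H1)] $h_{E+E'}=h_E+h_{E'}+O(1)$.
\item[(H2)] If $E\ge0$, then $h_E$ is bounded below outside $\Supp E$. If $E$ is semi-ample, then $h_E$ is bounded below everywhere.
\item[(H3)] If $k$ is finite and $E$ is ample, then $h_E\le c$ holds at only finitely many $K$-points, for each $c\in\mathbb R$.
\end{itemize}
Property (H3) comes from the fact that, over a finite field, $B$ has finitely many effective divisors of bounded degree.

When $K(x)/K$ is separable, let $R_x$ be the ramification divisor of $\nu$, defined in codimension one by the determinant of $\nu^*\Omega_{B/k}\to\Omega_{B_x/k}$.
The \textit{logarithmic discriminant} of $x$ is
$$d(x):=\frac{\deg R_x}{[K(x):K]}.$$
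It vanishes on $X(K)$.

\section{Jacobian ideals and conductors}\label{section:Jacobian}

We begin with a lemma on Fitting ideals.

\begin{lem}\label{lem:Fitting}
Let $R$ be a ring and let $M$ be a finitely presented $R$-module.
Let $\alpha:R^r\to M$ and $\beta:M\to R^r$ be homomorphisms, and put $\delta:=\det(\beta\circ\alpha)$.
Then
$$\delta\cdot\Fitt_{n+r}(M)\subseteq\Fitt_n(\Coker\alpha).$$
\end{lem}

\begin{proof}
Choose a surjection $R^N\to M$ with $c:=N-n-r\ge0$, and let $P$ be its kernel.
Lift the images under $\alpha$ of the standard basis to $a_1,\ldots,a_r\in R^N$.
Let $b_1,\ldots,b_r$ be the components of $R^N\to M\xrightarrow{\beta}R^r$.
These linear forms vanish on $P$, and $\delta=\det(b_i(a_j))$.

The ideal $\Fitt_{n+r}(M)$ is generated by the coordinates of the elements $w=w_1\wedge\cdots\wedge w_c$ of $\bigwedge^cR^N$ with $w_i\in P$.
The coordinates of $a_1\wedge\cdots\wedge a_r\wedge w$ are minors of size $N-n$ of a presentation of $\Coker\alpha$, so they lie in $\Fitt_n(\Coker\alpha)$.
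Contracting this element with $b_1,\ldots,b_r$ gives $\pm\delta w$.
Hence the coordinates of $\delta w$ lie in the same ideal.
\end{proof}

\begin{defn}\label{defn:Sigma}
Put $\mathfrak j:=\Fitt_n(\Omega_{X/K})$.
This ideal is non-zero, and its zero set is the complement of the smooth locus $X_{\mathrm{sm}}$ of $X$ over $K$.
We define
$$\Sigma:=\sum_D\ord_D(\mathfrak j)\,D,$$
where $D$ runs over the prime divisors on $X$.
\end{defn}

We have $\mathfrak j\subseteq\cO_X(-\Sigma)$.
Since $X_{\overline K}$ is Cohen--Macaulay, Serre's criterion shows that it is normal if and only if $\Sigma=0$.
On the other hand, $X$ is regular and $k$ is perfect, so $\Omega_{X/k}$ is locally free of rank $n+r$. Thus
\begin{equation}\label{eq:absolute}
\Fitt_{n+r}(\Omega_{X/k})=\cO_X.
\end{equation}

\begin{rem}\label{rem:smooth}
Every $x\in X(K^{\mathrm{sep}})$ lies in $X_{\mathrm{sm}}$, and in particular outside $\Supp\Sigma$.
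This well-known fact follows from \eqref{eq:absolute} and Lemma~\ref{lem:Fitting}, applied over $K(x)$ to
$$\Omega_{K/k}\otimes K(x)\to\Omega_{X/k}\otimes K(x)\to\Omega_{K(x)/k},$$
whose composite is an isomorphism.
\end{rem}

Let $\pi:Y\to X$ be the natural morphism.
It is a universal homeomorphism, because $Y$ is the normalization of the normal scheme $X$ in a purely inseparable extension.
Hence every Weil divisor on $Y$ is the pullback of a unique $\QQ$-divisor on $X$.
Moreover, $Y$ is obtained by extension of scalars from a variety that is finite and surjective over $X$.
Therefore a $\QQ$-divisor on $X$ is ample, semi-ample, nef, big or pseudo-effective if and only if its pullback is, and the two have the same Iitaka dimension.

Being regular, $X$ is a local complete intersection over $K$.
There is a natural map $\Omega^n_{X/K}\to\omega_X$, and its image is $\mathfrak j\cdot\omega_X$.
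Indeed, suppose that $X$ is locally defined in $\mathbb A^{n+c}_K$ by $F_1,\ldots,F_c$.
Then the image of $dz_{i_1}\wedge\cdots\wedge dz_{i_n}$ is, up to sign, the complementary minor of $(\partial F_i/\partial z_j)$ times a local generator of $\omega_X$.

\begin{defn}\label{defn:conductor}
Fix a non-zero rational $n$-form on $X$ over $K$.
Let $K_X$ and $K_Y$ be its divisors as a rational section of $\omega_X$ and of $\omega_Y$, respectively.
We define $\QQ$-divisors $\Gamma$ and $\Lambda$ on $X$ by
$$\pi^*\Gamma=\pi^*K_X-K_Y\quad\text{and}\quad\pi^*\Lambda=-K_Y.$$
Thus $\Gamma=K_X+\Lambda$. We put $h_{K_Y}:=-h_\Lambda$.
\end{defn}

The divisor $\pi^*\Gamma$ is independent of the chosen form.
It is the conductor of $Y\to X\otimes_KK^{1/p^\infty}$, which has been studied by Tanaka \cite{Tan18} and by Patakfalvi and Waldron \cite{PW22}.
We need only the following version of the classical inclusion of the Jacobian ideal in the conductor.

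\begin{lem}\label{lem:conductor}
We have $\Supp\Gamma\subseteq\Supp\Sigma$ and $\Gamma\le\Sigma$.
\end{lem}

\begin{proof}
Over $X_{\mathrm{sm}}$, the variety $Y$ is the base change of $X$, so $\Gamma$ vanishes there.
This proves the first assertion.

Let $D$ be a prime divisor on $X$, and let $D'$ be the prime divisor on $Y$ over it.
Since $\Omega^n_{X/K}$ has image $\mathfrak j\cdot\omega_X$, we can choose the form in Definition~\ref{defn:conductor} to be a section of $\Omega^n_{X/K}$ at the generic point of $D$ such that $\ord_DK_X=\ord_D\Sigma$.
Its pullback to $Y$ is regular at the generic point of $D'$, so $\ord_{D'}K_Y\ge0$.
Hence $\ord_D\Gamma\le\ord_D\Sigma$.
\end{proof}

\section{An upper bound for heights}\label{section:upper}

In this section we show that, away from a fixed divisor on $B$, a separable point can meet the closure of $\Sigma$ only where it is ramified over $B$.

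\begin{prop}\label{prop:upper}
Let $f:\cX\to B$ be a model on which $\Sigma$ extends to a Cartier divisor $\cS$.
Then there is an effective Cartier divisor $D$ on $B$ such that
$$\sigma_x^*\cS\le R_x+2\nu^*D$$
for all $x\in X(K^{\mathrm{sep}})$.
In particular, $h_\Sigma(x)\le d(x)+O(1)$ for these points.
\end{prop}

\begin{proof}
The divisor $\sigma_x^*\cS$ is defined by Remark~\ref{rem:smooth}.
Put
$$\mathfrak J:=\Fitt_n(\Omega_{\cX/B})\quad\text{and}\quad\mathfrak N:=\Fitt_{n+r}(\Omega_{\cX/k}).$$
On the generic fiber, $\mathfrak N$ is the unit ideal by \eqref{eq:absolute}, and $\mathfrak J$ is contained in $\cO_X(-\Sigma)$.
By coherence, there is an effective Cartier divisor $D$ on $B$ with
\begin{equation}\label{eq:vertical}
\cO_{\cX}(-f^*D)\subseteq\mathfrak N\quad\text{and}\quad
\mathfrak J\cdot\cO_{\cX}(-f^*D)\subseteq\cO_{\cX}(-\cS).
\end{equation}

Fix $x$ and a codimension one point $w$ of $B_x$.
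Let $R$ be its local ring, and let $\sigma:\operatorname{Spec}R\to\cX$ be the morphism induced by $\sigma_x$.
The point $\nu(w)$ has codimension one in $B$.
Since $k$ is perfect, $B$ is smooth at $\nu(w)$ and $B_x$ is smooth at $w$.
We thus have maps
$$\Omega_{B/k}\otimes R\xrightarrow{\ \alpha\ }\sigma^*\Omega_{\cX/k}\xrightarrow{\ \beta\ }\Omega_{R/k}$$
whose outer terms are free of rank $r$.
The cokernel of $\alpha$ is $\sigma^*\Omega_{\cX/B}$, and $\det(\beta\circ\alpha)$ is a local equation of $R_x$.
Fitting ideals commute with base change, so Lemma~\ref{lem:Fitting} gives
$$\ord_w(\mathfrak J\cdot R)\le\ord_wR_x+\ord_w(\mathfrak N\cdot R).$$
By \eqref{eq:vertical}, we also have
$$\ord_w(\mathfrak N\cdot R)\le\ord_w\nu^*D\quad\text{and}\quad
\ord_w\sigma_x^*\cS\le\ord_w(\mathfrak J\cdot R)+\ord_w\nu^*D.$$
These three inequalities prove the first assertion.
The second follows by taking degrees.
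\end{proof}

\begin{cor}\label{cor:bounded}
Let $E$ be a $\QQ$-divisor supported in $\Supp\Sigma$.
Then $h_E$ is bounded on $X(K)$.
\end{cor}

\begin{proof}
Choose $a>0$ with $a\Sigma\pm E\ge0$.
By Remark~\ref{rem:smooth} and (H2), we have $|h_E|\le ah_\Sigma+O(1)$ on $X(K)$.
The right-hand side is bounded above by Proposition~\ref{prop:upper}.
\end{proof}

\section{A lower bound for heights}\label{section:lower}

If $E$ is nef and $A$ is ample, then $h_E\ge-\varepsilon h_A-c_\varepsilon$ for every $\varepsilon>0$.
For $E=K_X$, we show that the constant can be chosen independently of $\varepsilon$.
The argument follows the method of \cite[\S6]{Eji19}, and we include the details.

Fix a model $f:\cX\to B$ on which $K_X$ extends to a Cartier divisor $\cK$.
We may choose $K_{\cX}$ so that $K_{\cX}|_X=K_X$.
After adding to $\cK$ the pullback of an effective divisor on $B$, we may assume that $\cK\ge K_{\cX}$.
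Write $F$ for the absolute Frobenius morphism and $q:=p^e$.
The trace map $F^e_*\cO_{\cX}((1-q)K_{\cX})\to\cO_{\cX}$ induces, for each Cartier divisor $M$ on $\cX$, a map
\begin{equation}\label{eq:trace}
F^e_*\cO_{\cX}(\cK+qM)\to\cO_{\cX}(\cK+M).
\end{equation}
Its restriction to $X$ is surjective, because $X$ is regular.

\begin{defn}
A $\QQ$-Cartier divisor on $\cX$ is \textit{semi-ample along $X$} if the complete linear system of some positive multiple has no base point on $X$.
\end{defn}

Sums of such divisors have the same property.
If $\cE$ is semi-ample along $X$, then $h_{\cE}\ge0$ on $X(\overline K)$.

The first lemma is standard (cf.\ \cite[Corollary~2.23]{Pat14} and \cite[\S3]{Eji19}).

\begin{lem}\label{lem:trace}
Let $L$ be an ample divisor on $X$.
There is $l_0$ such that the trace map
$$H^0\big(X,K_X+q(lL-K_X)\big)\to H^0(X,lL)$$
is surjective for all $l\ge l_0$ and $e\ge1$.
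\end{lem}

\begin{proof}
Let $\mathcal B$ be the kernel of the surjection $F_*\cO_X((1-p)K_X)\to\cO_X$.
Put $L_i:=lL+(p^i-1)(lL-K_X)$.
The map in question is the composite of the maps $H^0(X,L_{i+1})\to H^0(X,L_i)$ for $0\le i<e$.
The cokernel of the $i$-th map embeds in $H^1(X,\mathcal B(L_i))$.
For $l\gg0$ the divisor $lL-K_X$ is nef, and Fujita's vanishing theorem \cite{Fuj83} shows that these groups vanish for all $i\ge0$ at once.
\end{proof}

\begin{lem}\label{lem:generation}
Let $M$ be a Cartier divisor on $\cX$ that is semi-ample along $X$.
Suppose that $K_X+M|_X$ is base point free and that
$$H^0(X,K_X+qM|_X)\to H^0(X,K_X+M|_X)$$
is surjective for all $e$.
Then $|\cK+M+(r+1)f^*H|$ has no base point on $X$.
\end{lem}

\begin{proof}
Choose $u>0$ such that $V:=H^0(\cX,uM)$ has no base point on $X$.
Then $\bigoplus_{j\ge0}H^0(X,K_X+jM|_X)$ is a finitely generated module over the symmetric algebra of $V\otimes_kK$.
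Put $\mathcal G_j:=f_*\cO_{\cX}(\cK+jM)$.
It follows that there is $j_0$ such that the multiplication map
$$S^vV\otimes_k\mathcal G_j\to\mathcal G_{j+uv}$$
is generically surjective for all $j\ge j_0$ and $v\ge0$.

For $e\gg0$, write $q=j+uv$ with $j_0\le j<j_0+u$.
Apply $F^e_*$ to the multiplication map and compose with the direct image of \eqref{eq:trace}.
By hypothesis, we obtain a generically surjective map
$$\bigoplus F^e_*\mathcal G_j\to\mathcal G_1.$$
Only finitely many $j$ occur.
Hence, for $e\gg0$ and $1\le i\le r$, Serre vanishing gives
$$H^i\big(B,(F^e_*\mathcal G_j)((r+1-i)H)\big)\cong H^i\big(B,\mathcal G_j(q(r+1-i)H)\big)=0.$$
By Castelnuovo--Mumford regularity, $(F^e_*\mathcal G_j)((r+1)H)$ is globally generated.
Therefore the global sections of $\mathcal G_1((r+1)H)$ span its generic fiber $H^0(X,K_X+M|_X)$ over $K$.
As $K_X+M|_X$ is base point free, the lemma follows.
\end{proof}

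\begin{thm}\label{thm:lower}
Suppose that $K_X$ is nef. Then
$$h_{\cK}(x)\ge-(r+3)H^r$$
for all $x\in X(\overline K)$.
\end{thm}

\begin{proof}
Let $\cA$ be an ample Cartier divisor on $\cX$.
Fix an integer $m\ge1$, and put $L:=m\cK+\cA$ and
$$t:=\inf\{s\in\QQ_{\ge0}\mid L+sf^*H\text{ is semi-ample along }X\}.$$
Since $L|_X$ is ample, $t$ is finite.
For every rational $s>t$, the divisor $L+sf^*H$ is semi-ample along $X$.

We claim that $t\le m(r+2)$.
Take $l\ge2$ such that $lL|_X$ is base point free and the conclusion of Lemma~\ref{lem:trace} holds for $L|_X$ and $l$.
Let $N$ be the integer with
$$\Big(l-\frac1m\Big)t<N\le\Big(l-\frac1m\Big)t+1.$$
The Cartier divisor
$$M:=lL-\cK+Nf^*H=\Big(l-\frac1m\Big)L+Nf^*H+\frac1m\cA$$
is then semi-ample along $X$, and it satisfies the other hypotheses of Lemma~\ref{lem:generation} by the choice of $l$.
Thus $|lL+(N+r+1)f^*H|$ has no base point on $X$, and so
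$$lt\le N+r+1\le\Big(l-\frac1m\Big)t+r+2.$$
This proves the claim.

Consequently, $m\cK+\cA+m(r+3)f^*H$ is semi-ample along $X$, and
$$mh_{\cK}(x)+h_{\cA}(x)+m(r+3)H^r\ge0$$
for every $x\in X(\overline K)$.
Fixing $x$, dividing by $m$ and letting $m\to\infty$, we obtain the assertion.
\end{proof}

\section{Separable and rational points}\label{section:main}

\subsection{Vojta's inequality}

\begin{thm}\label{thm:Vojta}
For all $x\in X(K^{\mathrm{sep}})$, we have
$$h_{K_X}(x)\le h_{K_Y}(x)+d(x)+O(1).$$
Moreover, the following hold for an ample divisor $A$ on $X$ and $\varepsilon>0$.
\begin{itemize}
\item[(1)] If $-K_Y$ is pseudo-effective, then there is a proper closed subset $Z\subset X$ such that
$$h_{K_X}(x)\le d(x)+\varepsilon h_A(x)+O(1)$$
for all separable points $x$ outside $Z$.
\item[(2)] If $-K_Y$ is nef, then we can take $Z=\emptyset$. If $-K_Y$ is semi-ample, then we can also take $\varepsilon=0$.
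\item[(3)] If $K_X$ is nef, then $-h_{K_Y}(x)\le d(x)+O(1)$ for all separable points $x$.
\end{itemize}
\end{thm}

\begin{proof}
By Lemma~\ref{lem:conductor}, the divisor $\Sigma-\Gamma$ is effective and supported in $\Supp\Sigma$.
Remark~\ref{rem:smooth}, (H2) and Proposition~\ref{prop:upper} then give
$$h_{K_X}(x)-h_{K_Y}(x)=h_\Gamma(x)+O(1)\le h_\Sigma(x)+O(1)\le d(x)+O(1).$$

For (1), we may assume that $\varepsilon$ is rational.
The divisor $\Lambda+\varepsilon A$ is big, so it is $\QQ$-linearly equivalent to an effective $\QQ$-divisor.
Outside the support $Z$ of the latter, (H2) gives $h_{K_Y}\le\varepsilon h_A+O(1)$.
For (2), apply (H2) to the ample divisor $\Lambda+\varepsilon A$ or to the semi-ample divisor $\Lambda$, respectively.
Statement~(3) follows from the first inequality and Theorem~\ref{thm:lower}.
\end{proof}

\subsection{Finitely generated fields}

In this subsection, $k$ is finite.
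Thus $K$ is an arbitrary infinite finitely generated field of characteristic $p$.

\begin{lem}\label{lem:nondense}
Let $E$ be a $\QQ$-divisor on $X$ with $\kappa(X,E)\ge1$.
If $h_E$ is bounded above on $X(K)$, then $X(K)$ is not Zariski dense.
\end{lem}

\begin{proof}
We may assume that $E$ is effective and integral, and that there is a non-constant rational function $\varphi$ with $\operatorname{div}\varphi+E\ge0$.
Extend $E$ to a Cartier divisor $\cE$ on a model.
After adding the pullback of a divisor on $B$, we may assume that $\cE\ge0$ and $\operatorname{div}\varphi+\cE\ge0$.

For $x\in X(K)$ outside $\Supp E$, the divisor $\sigma_x^*\cE$ on $B$ is effective of bounded degree, and $\varphi(x)\in H^0(B,\sigma_x^*\cE)$.
There are finitely many such divisors, and each has finitely many sections.
Hence $X(K)$ lies in the union of $\Supp E$ and finitely many fibers of $\varphi$.
\end{proof}

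\begin{thm}\label{thm:points}
\leavevmode
\begin{itemize}
\item[(1)] The set $X(K)$ is not Zariski dense in each of the following cases:
\begin{itemize}
\item[(a)] $\kappa(X,\Sigma)\ge1$;
\item[(b)] one of $K_X$ and $-K_Y$ is big and the other is pseudo-effective;
\item[(c)] $K_X$ is nef and $\kappa(Y,-K_Y)\ge1$.
\end{itemize}
\item[(2)] The set $X(K)$ is finite in each of the following cases:
\begin{itemize}
\item[(a)] some ample divisor is supported in $\Supp\Sigma$;
\item[(b)] one of $K_X$ and $-K_Y$ is ample and the other is nef.
\end{itemize}
\end{itemize}
\end{thm}

\begin{proof}
By Corollary~\ref{cor:bounded} and Lemma~\ref{lem:conductor}, the heights $h_\Sigma$ and $h_\Gamma$ are bounded on $X(K)$.
In case~(1)(a), we apply Lemma~\ref{lem:nondense} to $\Sigma$.
In case~(1)(b), the divisor $\Gamma=K_X+\Lambda$ is big, and we apply the lemma to $\Gamma$.
In case~(1)(c), we have $\kappa(X,\Lambda)\ge1$, and $h_\Lambda$ is bounded above on $X(K)$ by Theorem~\ref{thm:Vojta}~(3).
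So the lemma applies to $\Lambda$.

Case~(2)(a) follows from Corollary~\ref{cor:bounded} and (H3).
In case~(2)(b), the divisor $\Gamma$ is ample, and we conclude in the same way.
\end{proof}

\begin{cor}\label{cor:rho1}
Suppose that $X$ has Picard number one and is not geometrically normal.
Then $X(K)$ is finite.
\end{cor}

\begin{proof}
The divisor $\Sigma$ is effective and non-zero, hence ample.
\end{proof}

A complete intersection of dimension at least three in projective space has Picard group $\mathbb Z$ by \cite[Expos\'e~XII, Corollaire~3.7]{SGA2}, so the corollary applies to it.

\subsection{Algebraically closed constant fields}

When $k$ is algebraically closed, rational points may move in families.
The expected conclusion is then that a variety with dense rational points is dominated by one defined over $k$ (cf.\ \cite[Conjecture~1.1]{GR13}).

\begin{thm}\label{thm:geometric}
Suppose that $k$ is algebraically closed and that $\Sigma$ is big.
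The latter holds if one of $K_X$ and $-K_Y$ is big and the other is pseudo-effective.
If $X(K)$ is Zariski dense, then there are a variety $T$ over $k$ and a dominant rational map $T\otimes_kK\dashrightarrow X$.
\end{thm}

\begin{proof}
The second sentence follows from $\Gamma\le\Sigma$.
Since $\Sigma$ is big and effective, there are $m\ge1$ and $\varphi_1,\ldots,\varphi_N\in H^0(X,m\Sigma)$ that generate the function field of $X$ over $K$.
They define a morphism $\Phi:X_{\mathrm{sm}}\to\mathbb A^N_K$ that is birational onto the closure $X'$ of its image.

Choose $\cS$ in Proposition~\ref{prop:upper} so that $\operatorname{div}\varphi_i+m\cS\ge0$ for every $i$.
For $x\in X(K)$, the proposition gives $\sigma_x^*\cS\le2D$.
Hence $\Phi(X(K))$ lies in the finite-dimensional $k$-vector space $V:=H^0(B,2mD)^{\oplus N}\subset K^N$.

Regard $V$ as an affine space over $k$, and let $T'\subseteq V$ be the reduced closure of $\Phi(X(K))$.
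The inclusion $V\subset K^N$ defines a linear morphism $V\otimes_kK\to\mathbb A^N_K$.
The points of $\Phi(X(K))$ are dense in the reduced scheme $T'\otimes_kK$, so this scheme is mapped into $X'$.
Its image contains $\Phi(X(K))$, which is dense in $X'$.
We take for $T$ an irreducible component of $T'$ such that $T\otimes_kK$ dominates $X'$.
\end{proof}

\section{Examples}\label{section:examples}

The first example shows that Theorem~\ref{thm:points}~(2) applies over global fields for all $n$ and $p$.

\begin{eg}\label{eg:global}
Let $k$ be a sufficiently large finite field.
Put $K:=k(t)$ and $K':=k(\tau)$, where $\tau^p=t$.
Let $W:=(\mathbb P^1_k)^n$, with affine coordinates $z_1,\ldots,z_n$.
Fix $a\ge1$, take general sections $s_0,\ldots,s_n$ of $\cO_W(a,\ldots,a)$, and put $S:=\{s_0=0\}$.

The section $\xi:=\sum_{i=1}^ns_i^p\,\partial_{z_i}$ of $T_W(pS)$ vanishes exactly where, for every $i$, either $s_i=0$ or $z_i=\infty$.
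This set is finite and disjoint from $S$.
Hence $s_0^p\partial_\tau+\xi$ spans a line subbundle $\mathcal F\cong\cO(-pS)$ of the tangent bundle of $W\times\mathbb A^1_\tau$.
It is generically spanned by
$$\partial:=\partial_\tau+\sum_{i=1}^n(s_i/s_0)^p\,\partial_{z_i}.$$
The coefficients are $p$-th powers, so $\partial^p=0$ and $\mathcal F$ is $p$-closed.
By \cite[\S\S2--3]{Eke87}, the quotient $\rho:W\times\mathbb A^1\to Q$ by $\mathcal F$ has degree $p$, the variety $Q$ is smooth, and
$$\rho^*K_Q\sim K_{W\times\mathbb A^1}-(p-1)c_1(\mathcal F).$$

Let $X$ be the generic fiber of $t:Q\to\mathbb A^1$.
It is regular, and it is projective because it is finite over $W^{(p)}\otimes_kK$.
As $\partial\tau=1$, the function $\tau$ does not lie in $K(X)$, so $W\otimes_kK'\to X\otimes_KK'$ is finite and birational.
Thus $X$ is geometrically integral, $Y\cong(\mathbb P^1)^n$, and
$$\pi^*K_X\sim K_Y+p(p-1)S.$$
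We see that $-K_Y$ is ample, and that $K_X$ is ample unless $(p,a)=(2,1)$, in which case it is numerically trivial.
In either case $X(K)$ is finite.

In coordinates, define $g_i$ by $g_i(z_1^p,\ldots,z_n^p)=(s_i/s_0)^p$, and put $y_i:=z_i^p$ and $u_i:=z_i-\tau g_i(y)$.
Then $X$ is a regular projective model of the system
$$y_i=u_i^p+t\,g_i(y_1,\ldots,y_n)^p\qquad(1\le i\le n).$$
\end{eg}

Finiteness can also occur for Fano varieties.

\begin{eg}
Let $K:=\mathbb F_p(t_0,\ldots,t_n)$, and let $m$ be a positive multiple of $p$.
Let $G\in\mathbb F_p[z_0,\ldots,z_n,y]$ be homogeneous of degree $m-2$, such that $G(0,\ldots,0,1)\ne0$ and $y^2G$ is not a $p$-th power.
Define $X\subset\mathbb P^{n+1}_K$ by
$$t_0z_0^m+\cdots+t_nz_n^m+y^2G=0.$$
The derivatives with respect to the $t_i$ have no common zero on $X$, so $X$ is regular.
Since $H^0(X,\cO_X)=K$, it is geometrically irreducible.
Some partial derivative of $y^2G$ is a non-zero form of degree $m-1$, so $X$ is generically smooth.
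On the other hand, the derivatives with respect to $y$ and the $z_i$ all vanish on $\{y=0\}$.
Thus $\Supp\Sigma$ contains a hyperplane section, and $X(K)$ is finite.
The same holds over every finite separable extension of $K$.
For $m\le n+1$, the divisor $-K_X$ is ample.
\end{eg}

Finally, the non-vanishing of $\Sigma$ alone does not suffice.

\begin{eg}\label{eg:dense}
Let $K:=\mathbb F_p(s,t)$, and let $X$ be the blow-up of $\mathbb P^2_K$ at the closed point $\{z_1^p=s,\ z_2^p=t\}$.
Then $X$ is regular, and it has the chart
$$z_1^p-s=w(z_2^p-t).$$
On this chart, $\mathfrak j$ is generated by $z_2^p-t$.
Hence $\Sigma$ is the exceptional divisor and $\kappa(X,\Sigma)=0$, while $X(K)$ is Zariski dense.
Similarly, by Theorem~\ref{thm:points}, every regular projective model of Voloch's surface \cite{Vol95} satisfies $\kappa(X,\Sigma)=0$.
\end{eg}

\end{document}
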